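\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tor}{Tor}

\title{Undistorted subgroups of free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
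Let $G=F\rtimes_\phi\Z$ be the mapping torus of an arbitrary automorphism of a finitely generated free group. We prove that a finitely generated subgroup $H$ is undistorted in $G$ if and only if every conjugacy class of $G$ meets $H$ in finitely many conjugacy classes of $H$. In particular, finitely generated subgroups of finite height are undistorted. For hyperbolic free-by-cyclic groups, this answers a question of Swarup. When $\phi$ grows polynomially, we show that distortion is always detected in the linearly growing part of $G$. The main step is a tameness statement for an exponentially growing stratum, which we obtain by combining a bound on Euler characteristics with an isoperimetric inequality in the transition graph of a train track map.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a finitely generated subgroup of a finitely generated group $G$. The \emph{distortion function} $\Delta^G_H(n)$ is the largest $H$-length of an element of $H$ whose $G$-length is at most $n$. We call $H$ \emph{undistorted} if this function grows at most linearly. In a hyperbolic group, the undistorted subgroups are the quasiconvex ones.

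For hyperbolic $3$-manifolds of finite volume, the tameness theorem \cite{Ago04,CG06} and the covering theorem \cite{Can96} show that the only distorted subgroups are virtual fibers. Free-by-cyclic groups $G=F\rtimes_\phi\Z$, with $F$ free of finite rank, generalize the groups of fibered $3$-manifolds with boundary. Their subgroups are much more varied. They can have Ackermannian distortion, both when $\phi$ grows polynomially \cite{DR13} and when $G$ is hyperbolic \cite{BDR13}.

\begin{ques}\label{ques:main}
Which finitely generated subgroups of a free-by-cyclic group are undistorted?
\end{ques}

Nguyen \cite{Ngu26} answered this question when $\phi$ grows linearly, and left it open for polynomial growth of degree at least two. Linton \cite[Section~1.1]{Lin25} raised it for hyperbolic $G$. In this paper we answer it for every $\phi$.

\subsection{Fusion}
Our criterion mentions neither the monodromy nor a splitting.

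\begin{defn}\label{defn:fusion}
A subgroup $H\le G$ has \emph{finite fusion} if, for every $c\in G$, the elements of $H$ that are conjugate to $c$ in $G$ fall into finitely many conjugacy classes of $H$.
\end{defn}

Recall that $H$ has \emph{finite height} if there is $n$ such that $\bigcap_{i=1}^n g_i^{-1}Hg_i$ is finite whenever the cosets $Hg_1,\dots,Hg_n$ are distinct \cite{GMRS98}. In a torsion-free group, finite height implies finite fusion.

\subsection{Main results}

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro}
Let $G=F\rtimes_\phi\Z$, where $F$ is a finitely generated free group and $\phi$ is any automorphism. A finitely generated subgroup of $G$ is undistorted if and only if it has finite fusion.
\end{thm}

Thus distortion, however large, is always visible on a single conjugacy class.

\begin{cor}\label{cor:height}
Every finitely generated subgroup of finite height in $G$ is undistorted. In particular, so is every finitely generated malnormal subgroup.
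\end{cor}

Quasiconvex subgroups of hyperbolic groups have finite height \cite{GMRS98}. Swarup asked whether the converse holds for finitely presented subgroups \cite[Question~1.8]{Bes}. In the next statement, the free kernel may have infinite rank.

\begin{cor}\label{cor:swarup}
Let $\Gamma$ be a hyperbolic group which is virtually free-by-cyclic. A finitely generated subgroup of $\Gamma$ is quasiconvex if and only if it has finite height.
\end{cor}

By \cite{KL24} and the recent preprint \cite{OAI26}, this covers all hyperbolic one-relator groups.

The proof of Theorem~\ref{thm:intro} is an induction on the rank of $F$, and it has two parts. The first part treats polynomial growth. It uses the linear case as the base of an induction on the degree, as anticipated in \cite[Section~1.4]{Ngu26}.

\begin{thm}[Theorem~\ref{thm:poly}]
Let $\phi$ be polynomially growing, with a completely split train track representative. A finitely generated subgroup of $G$ is undistorted if and only if its intersections with the conjugates of the mapping tori of the components of the subgraph of fixed and linear edges are undistorted.
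\end{thm}

The second part treats an exponentially growing top stratum. Here $G$ acts by homotheties on an $\mathbb R$-tree, and $H$ spans a subtree $\tau$. The maximal unbranched arcs of $\tau$ are called \emph{gaps}. We show that finite fusion leaves only finitely many orbits of gaps, and only finitely many orbits of train track edges in $\tau$ which are small neither for a gap nor for a part of one (Theorem~\ref{thm:gaps}). Relative quasiconvexity of $H$ follows (Proposition~\ref{prop:relqc}).

\subsection{Relation with $3$-manifolds and earlier work}
In the theory of Kleinian groups, a degenerate end is exhausted by surfaces of bounded area \cite{Bon86,Can96}. In our proof, a bound on Euler characteristics yields finite sets of edges with a bounded number of exits (Section~\ref{sec:gaps}). Finite fusion then forces these sets to have bounded size (Section~\ref{sec:boundary}). The first step adapts the relative rank argument of Feighn and Handel \cite{FH99}. We also use a homological idea of Jaikin-Zapirain and Linton \cite{JZL25}.

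Several special cases were known. Subgroups of the fiber were studied by Scott and Swarup \cite{SS90} for surface bundles, and by Mj and Rafi \cite{MR18} and Dowdall and Taylor \cite{DT17} for fully irreducible monodromy. Mitra \cite{Mit04} answered Swarup's question for hyperbolic edge groups of splittings with hyperbolic vertex groups. Linton \cite{Lin25} proved that a finitely generated subgroup of a mapping torus is locally quasiconvex relative to its maximal sub-mapping tori. That theorem leaves the groups $F\rtimes\Z$ themselves as the case to be understood.

We do not compute the distortion of the distorted subgroups. Nor do we prove the finer conjecture, stated in \cite[Section~1.1]{Lin25}, on semi-fibers for fully irreducible monodromy.

\subsection{Outline}
Section~\ref{sec:prelim} contains background and a finiteness lemma for intersections. Section~\ref{sec:iso} introduces an isoperimetric property which is carried through the induction. Section~\ref{sec:poly} treats polynomial growth. Sections~\ref{sec:tree}, \ref{sec:boundary} and~\ref{sec:gaps} treat an exponentially growing stratum. The main theorem and its corollaries are proved in Section~\ref{sec:main}. Section~\ref{sec:examples} gives examples.

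\section{Preliminaries}\label{sec:prelim}

\subsection{Free-by-cyclic groups}
We write $G=\langle F,t\mid t^{-1}xt=\phi(x)\rangle$, and $q\colon G\to\Z$ is the map with kernel $F$ and $q(t)=1$. We denote by $d$ a word metric on $G$. Throughout, $H\le G$ is finitely generated. The trivial group counts as cyclic. The letter $C$ denotes constants which may change from line to line.

A \emph{sub-mapping torus} is a subgroup $F_0\rtimes\langle s\rangle$, where $q(s)\ne0$ and $F_0\le F$ is finitely generated and normalized by $s$. Sub-mapping tori are undistorted \cite[Lemma~4.1]{Mut24}. Every non-cyclic subgroup of $G$ contains $\Z^2$ or a non-abelian subgroup of $F$. By \cite{FH99}, every finitely generated $L\le G$ has a finite aspherical presentation, and if $\chi(L)=0$ then $L$ is cyclic or a sub-mapping torus. Some positive power of $[\phi]$ is rotationless, and a rotationless outer automorphism is represented by a completely split train track map, or CT \cite{FH11}.

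The group $G$ acts on the right on $H\bs G$. Let $\Fix(c)$ be the set of points fixed by $c$. The $H$-conjugacy classes in Definition~\ref{defn:fusion} correspond to the orbits of the centralizer $C_G(c)$ on $\Fix(c)$. Hence
\begin{equation}\label{eq:fix}
\text{if $H$ has finite fusion and $C_G(c)$ is cyclic, then $\Fix(c)$ is finite.}
\end{equation}

\subsection{Intersections with sub-mapping tori}
The automorphism $\phi$ extends to the universal field of fractions of $\Q F$. Let $\DD\supset\Q G$ be the division ring of twisted Laurent series in $t$ over this field. The map $q$ extends to a valuation on $\DD$. We will use the following observation. Suppose that $L\le G$ acts freely on a set $E$, with a level function $E\to\Z$ such that $g\in L$ shifts levels by $q(g)$. If $A$ is an endomorphism of $\Q[E]$ which raises levels by one, then
\begin{equation}\label{eq:inj}
1-A\ \text{ is injective on }\ \DD\otimes_L\Q[E].
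\end{equation}
Indeed, the terms of least valuation cannot cancel. Note also that $\DD\otimes_L\Q=0$ if $L\ne1$.

\begin{lem}\label{lem:howson}
Let $M$ be a sub-mapping torus. Each group $H\cap gMg^{-1}$ is finitely generated, and it is non-cyclic for only finitely many double cosets $HgM$.
\end{lem}

\begin{proof}
By M.~Hall's theorem we may pass to subgroups of finite index and assume that $M=F_0\rtimes\langle t\rangle$, with $F_0$ a free factor of $F$ of corank $r$. Let $\Delta$ be the kernel of $\Q[G/M]\to\Q$. The presentation of $G$ relative to $M$ gives a resolution
\[
0\to\Q G^r\xrightarrow{\,1-A\,}\Q G^r\to\Delta\to0,
\]
where $A$ raises levels by one. By \eqref{eq:inj}, $\Tor_1^L(\DD,\Delta)=0$ for all $L\le G$. The case $F_0=1$ shows that $H_2(L;\DD)=0$ for all $L\le G$.

Let $\Delta_H\subset\Delta$ be the kernel of $\Q[H/H\cap M]\to\Q$. The quotient $\Delta/\Delta_H$ is a permutation module, so it has projective dimension at most $2$ and $\Tor^H_2(\DD,\Delta/\Delta_H)=0$. Therefore $\Delta_H$ has projective dimension at most $1$ and $\Tor_1^H(\DD,\Delta_H)=0$. It is also a quotient of the augmentation ideal $I_H$. So there is an exact sequence $0\to Q\to\Q H^k\to\Delta_H\to0$ with $Q$ projective and $\DD\otimes Q$ finite-dimensional.

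We now argue as in \cite{JZL25}. Write $Q$ as a summand of a free module. Since $\DD\otimes Q$ is finite-dimensional, $Q$ involves only finitely many coordinates. So $Q$ is a summand of a finitely generated module, and $\Delta_H$ is finitely presented. The kernel $\Q H\cdot I_{H\cap M}$ of $I_H\to\Delta_H$ is then finitely generated, and hence so is $H\cap M$. The same applies to the conjugates of $M$.

Since $\Tor_1^H(\DD,\Delta)=0$, we have
\[
\sum_{HgM}\dim H_1(H\cap gMg^{-1};\DD)\le\dim H_1(H;\DD)<\infty .
\]
So, apart from finitely many double cosets, a non-cyclic intersection has Euler characteristic zero and is a sub-mapping torus. By \cite[Theorem~1.1]{Lin25}, all non-cyclic sub-mapping tori in $H$ are $H$-conjugate into finitely many of them, say $F_j\rtimes\langle s_j\rangle$. Each remaining double coset thus has a representative $g\in F$ with $F_j\cap gF_0g^{-1}\ne1$ for some $j$. There are finitely many such double cosets $F_jgF_0$ \cite{Sta83}.
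\end{proof}

\begin{lem}\label{lem:index}
Let $G_1=F\rtimes\langle t^m\rangle$, with $m\ge1$. Then $H$ has finite fusion in $G$ if and only if $H\cap G_1$ has finite fusion in $G_1$.
\end{lem}

\begin{proof}
A conjugacy class splits into finitely many classes in a subgroup of finite index. This gives one implication. For the other, it suffices to show that the $m$-th roots in $H$ of a given $z\in H$ fall into finitely many classes. If $q(z)=0$, there is at most one root. Otherwise $C_G(z)$ is a sub-mapping torus, because fixed subgroups of automorphisms of $F$ are finitely generated. By Lemma~\ref{lem:howson}, $C_H(z)/\langle z\rangle$ is finitely generated and virtually free. It has finitely many classes of torsion elements, and a root of $z$ is determined by its image in this quotient.
\end{proof}

\subsection{Relative hyperbolicity}\label{subsec:relhyp}
We use the following theorem of Ghosh \cite{Gho23}. In rank two it follows from Thurston's hyperbolization theorem. The inequality on ranks is from \cite{GL95}.

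\begin{thm}\label{thm:ghosh}
Let $[\phi]$ be rotationless with a topmost attracting lamination $\Lambda$. Then $G$ is hyperbolic relative to the normalizers of the groups in the nonattracting subgroup system of $\Lambda$. These are sub-mapping tori whose fibers have smaller rank than $F$.
\end{thm}

Suppose that $G$ is relatively hyperbolic, with relative Cayley graph $\widehat G$. A subgroup $H$ is \emph{relatively quasiconvex} if the vertices of all $\widehat G$-geodesics between points of $H$ lie at uniformly b[ounded](#) $d$-distance from $H$. Undistorted subgroups are relatively quasiconvex \cite[Theorem~1.5]{Hru10}. An element is \emph{loxodromic} if it is not conjugate into a peripheral subgroup. Loxodromic elements have cyclic centralizers. A nontrivial subgroup with no loxodromic element is conjugate into a peripheral subgroup.

The next lemma is a form of the Floyd inequality (compare \cite{GP13}).

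\begin{lem}\label{lem:floyd}
There is $\theta<1$ with the following property. If $v_0,\dots,v_m$ is a path in $\widehat G$ and $p$ is a vertex of a geodesic from $v_0$ to $v_m$, then $W:=\sum_i\theta^{d(p,v_i)}\ge1/2$.
\end{lem}

\begin{proof}
By \cite[Theorem~3.26]{Osi06}, there is $\nu$ such that each vertex on a side of a geodesic triangle in $\widehat G$ is within $d$-distance $\nu$ of a vertex on the other two sides. Choose $\theta$ with $\theta^{3\nu}=1/2$, and use induction on $m$. The case $m\le1$ is clear.

Choose $i$ so that the terms before $v_i$, and the terms after $v_i$, each contribute at most $W/2$. Then $p$ is within distance $3\nu$ of a vertex $p'$ which is either one of $v_{i-1},v_i,v_{i+1}$, or lies on a geodesic $[v_0,v_{i-1}]$ or $[v_{i+1},v_m]$. In the first case $W\ge\theta^{3\nu}$. In the second case the sum for $p'$ and the corresponding subpath is at most $\theta^{-3\nu}W/2=W$, and it is at least $1/2$ by induction.
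\end{proof}

If $G$ acts on a simplicial tree $T$, we write $T_H$ for the minimal $H$-invariant subtree, or for a fixed vertex if there is one. The quotient $H\bs T_H$ is finite. We write $H_v=H\cap G_v$.

\begin{lem}\label{lem:combination}
Suppose that $G$ is relatively hyperbolic and acts on a tree $T$. If $H_v$ is relatively quasiconvex for every vertex $v$ of $T_H$, then so is $H$.
\end{lem}

\begin{proof}
Choose equivariantly an $H_v$-orbit $O_v\subset H$ for each vertex $v$ of $T_H$. Adjacent vertices have orbits at bounded distance, and the orbit map $G\to T$ sends $O_v$ boundedly close to $v$. Given $h\in H$, follow a geodesic $v_0,\dots,v_m=hv_0$ in $T_H$. We obtain a path from $1$ to $h$ which consists of $\widehat G$-geodesics with endpoints in the sets $O_{v_i}$, joined by paths of bounded $d$-length. All vertices of the $i$-th geodesic are within distance $C$ of $O_{v_i}$.

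A $d$-ball of radius $r\ge1$ therefore meets at most $Cr$ of these geodesics, each in at most $2r+1$ vertices. If $p$ is a vertex of a geodesic $[1,h]$ and $D=d(p,H)$, then Lemma~\ref{lem:floyd} gives $1/2\le C\sum_{r\ge D-C}(r+1)^2\theta^r$. So $D$ is bounded.
\end{proof}

\section{An isoperimetric property}\label{sec:iso}

Let $\Omega$ be a finitely generated group acting on a set. For a finite subset $S$, let $\partial_\Omega S$ be the set of edges of the Schreier graph with exactly one endpoint in $S$. Changing the generators, or passing to a finitely generated subgroup, increases $|\partial_\Omega S|$ by at most a constant factor.

\begin{defn}\label{defn:I}
The action of $\Omega$ has \emph{property} (I) if for every $B$ there are a constant $C$ and a finite set $\Xi\subset\Omega\setminus\{1\}$ such that the following holds. If $S$ is finite and $|\partial_\Omega S|\le B$, then all but at most $C$ points of $S$ are fixed by some element of $\Xi$.

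A subgroup $H\le G$ has property (I) if the action on $H\bs G$ of every finitely generated non-cyclic $\Omega\le G$ has it.
\end{defn}

Property (I) is preserved by finite disjoint unions of $\Omega$-sets. To prove it for $\Omega$, it suffices to prove it for one non-cyclic subgroup of $\Omega$.

\begin{lem}\label{lem:I}
Let $\Omega\le G$ be finitely generated and non-cyclic.
\begin{enumerate}
\item An action of $\Omega$ with cyclic stabilizers has property \textup{(I)}.
\item So does an action of a free group $\Omega$ whose Schreier graph has finite core.
\item Let $M\supset\Omega$ be a sub-mapping torus. If every $g^{-1}Hg\cap M$ has property \textup{(I)} in $M$, then the action of $\Omega$ on $H\bs G$ has property \textup{(I)}.
\item If $G=F\times\Z$, then $H$ is undistorted, has finite fusion, and has property \textup{(I)}.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $\Omega$ is $F_2$ or $\Z^2$. For $F_2$, each component of the Schreier graph has at most one cycle, so $|\partial_\Omega S|\ge|S|$. For $\Z^2$, at most $B$ orbits meet $S$. Consider one of them, with stabilizer generated by $(a,b)$. If $0<\max\{|a|,|b|\}\le B$, then its points are fixed by an element from a finite set. If the maximum exceeds $B$, then $S$ misses an entire row or column of the orbit. In this case, and for a free orbit, the part of $S$ in the orbit lifts to the plane with the same boundary. So it has bounded size.

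(2) The complement of the core is a forest, and $S$ has at most $|\partial_\Omega S|$ points in it.

(3) The $M$-set $H\bs G$ is the disjoint union of the sets $(g^{-1}Hg\cap M)\bs M$. Apply Lemma~\ref{lem:howson} and (1).

(4) For undistortion see \cite[Lemma~8.6]{Lin25}. Let $P$ be the projection of $H$ to $F$. Stallings graphs show that $P$ has finite fusion in $F$, and so $H$ has finite fusion in $G$.

If $\Omega\cong\Z^2$, then (I) follows from (1) and (3) with $M=\Omega$. So let $\Omega\le F$. Its Schreier graph on $P\bs F$ has finite core \cite{Sta83}, and it is covered by the Schreier graph on $H\bs G$. As in (2), $S$ has at most $B$ points outside the preimage of the core. Let $y$ be a vertex of the core. If its stabilizer is cyclic, then (1) applies to the orbits above that of $y$. Otherwise we fix a nontrivial commutator in the stabilizer of $y$. It fixes every point above $y$.
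\end{proof}

We say that an action on a tree is \emph{acylindrical} if all sufficiently long paths have trivial stabilizer.

\begin{defn}
Let $G$ act on a tree $T$. The subgroup $H$ is \emph{proper on $T$} if there is $k$ such that, for every path $\sigma$ with $k$ edges, the set $\{g\in G: g\sigma\subset T_H\}$ is a finite union of cosets $Hg$.
\end{defn}

\begin{lem}\label{lem:proper}
Let $G$ act acylindrically and cofinitely on a tree $T$. Assume that the vertex and edge stabilizers are sub-mapping tori, and that the edge stabilizers are abelian. If $H$ is proper on $T$, and every $H_v$ has finite fusion and property \textup{(I)} in $G_v$, then $H$ has both properties in $G$.
\end{lem}

\begin{proof}
Let $\Omega_1\le G$ be a finitely generated group acting freely on $T$, with a fixed basis. Its minimal subtree is locally finite. So there are finitely many paths of length $k$ such that the axis of each cyclically reduced word contains one of them. If such a word fixes $Hg$, then $g$ maps its axis into $T_H$. By properness, the Schreier graph of $\Omega_1$ on $H\bs G$ has finite core.

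It follows that $\Fix(c)$ is finite if $c$ is not elliptic. It also follows that (I) holds for every non-cyclic $\Omega$ without a fixed vertex, since $\Omega$ contains such a group $\Omega_1$ of rank two. For elliptic $\Omega$, apply Lemma~\ref{lem:I}(3).

Now let $c$ be elliptic. Each conjugate of $c$ in $H$ is $H$-conjugate into one of finitely many groups $H_v$. So it suffices to show that the class of $c$ meets $G_v$ in finitely many $G_v$-classes. Two elements of $G_v$ which are conjugate in $G$ but not in $G_v$ are conjugate in $G_v$ into incident edge groups. An edge group is undistorted and free abelian, so it has finitely many elements with the same stable length as $c$.
\end{proof}

\begin{lem}\label{lem:peripheral}
Let $G$ be hyperbolic relative to sub-mapping tori, and let $P$ range over the conjugates of the peripheral subgroups.
\begin{enumerate}
\item If $H$ has finite fusion, then every $H\cap P$ has finite fusion in $P$.
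\item Let $H$ be relatively quasiconvex. Then $H$ is undistorted if and only if every $H\cap P$ is undistorted in $P$. If every $H\cap P$ has finite fusion and property \textup{(I)} in $P$, then $H$ has both properties in $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $P$ is malnormal. The statement on distortion is \cite[Theorem~1.4]{Hru10}.

Let $\Omega_1$ be a free subgroup which is quasi-isometrically embedded in $\widehat G$. If a cyclically reduced word $\omega$ in its basis fixes $Hg$, then the line through $g$ labelled by the powers of $\omega$ is a uniform quasi-geodesic of $\widehat G$, at finite distance from $H$. By \cite[Proposition~3.15]{Osi06} and relative quasiconvexity, $d(g,H)$ is uniformly bounded. So the Schreier graph of $\Omega_1$ has finite core. As before, this handles loxodromic elements, and non-cyclic subgroups which lie in no $P$.

For $\Omega\le P$, apply Lemma~\ref{lem:I}(3). For a nontrivial $c\in P$, use malnormality and the fact that the nontrivial groups $H\cap P$ fall into finitely many $H$-classes \cite[Theorem~9.1]{Hru10}.
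\end{proof}

\begin{lem}\label{lem:cyclic}
Let $G$ act cofinitely on a tree whose vertex stabilizers are sub-mapping tori and whose edge stabilizers are generated by elements outside $F$. If $H$ is undistorted, or has finite fusion, then each $H_v$ has the same property in $G_v$.
\end{lem}

\begin{proof}
Outside $T_H$ the groups $H_v$ are cyclic, so let $v\in T_H$. An excursion from $H_v$ of a path in $H$ leaves and returns through one coset of an edge group. Since $q$ is Lipschitz, the excursion can be replaced by a path of comparable length in that coset. Thus $H_v$ is undistorted in $H$.

Two elements of $H_v$ which are conjugate in $H$ but not in $H_v$ are conjugate in $H_v$ into finitely many edge groups. Each edge group has at most one element with a given value of $q$. Thus $H_v$ has finite fusion in $H$. Both properties are transitive, and the lemma follows.
\end{proof}

\section{Polynomial growth}\label{sec:poly}

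\subsection{Linear growth}\label{subsec:linear}
Let $\phi$ be linearly growing and UPG. Then $G$ acts cofinitely on a bipartite tree $T$ with the following properties (see \cite[Section~2.3]{Ngu26} and the references there).
\begin{itemize}
\item A white vertex $w$ has stabilizer $F_w\times\langle t_w\rangle$, with $F_w$ non-abelian and $q(t_w)=1$.
\item A black vertex has stabilizer $\Z^2$, which fixes all incident edges.
\item The stabilizers of two black neighbours of $w$ intersect in $\langle t_w\rangle$.
\item If $w\ne w'$ have a common neighbour $b$, then $\langle t_w,t_{w'}\rangle$ has finite index in $G_b$.
\end{itemize}
In particular the action is acylindrical.

Call a path $w_0,b_1,w_1,b_2,w_2,b_3,w_3$ in $T_H$ \emph{horizontal} if $H\cap\langle t_{w_i}\rangle=1$ for all $i$ and $H_{b_j}\ne1$ for all $j$. In the language of \cite{Ngu26}, such a path exists exactly when some horizontal component does not consist of one piece. So \cite[Theorem~1.3]{Ngu26} says that $H$ is distorted if and only if $T_H$ contains a horizontal path.

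\begin{prop}\label{prop:linear}
If $T_H$ contains a horizontal path, then $H$ does not have finite fusion. Otherwise $H$ is proper on $T$, has finite fusion, and has property \textup{(I)}.
\end{prop}

\begin{proof}
Given a horizontal path, choose $1\ne u_j\in H_{b_j}$ and write $t_i=t_{w_i}$. After replacing $u_2$ by a power, we have $u_2=t_1^\alpha t_2^\beta$ with $\alpha\ne0$. Neither $u_1$ nor $u_3$ fixes $b_2$. So $c=u_1u_3$ is not elliptic, and its centralizer is cyclic. For all $n$,
\begin{equation}\label{eq:twist}
t_1^{\alpha n}\,c\,t_1^{-\alpha n}=u_1u_2^nu_3u_2^{-n}\in H.
\end{equation}
The cosets $Ht_1^{\alpha n}$ are distinct, so $H$ does not have finite fusion by \eqref{eq:fix}.

For the converse, we first claim that the translates in $T_H$ of a given path $b,w,b'$ fall into finitely many $H$-orbits. We may fix the middle vertex $w$. The neighbours of $w$ in $T_H$ correspond to lines in a Cayley tree of $F_w$, and they form finitely many orbits under the projection $P$ of $H_w$. So all these lines meet one $P$-cocompact subtree. For any two of them, the bridge between them, or their bounded intersection, also meets this subtree. The claim follows.

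Suppose that $H$ is not proper. Then there are a path $\sigma=(b_0,w_0,\dots,w_3,b_4)$ and infinitely many distinct cosets $Hg_n$ with $g_n\sigma\subset T_H$. By the claim we may pass to a subsequence, and translate $\sigma$, so that $Hg_n=Ht_{w_i}^{m_i(n)}$ for $0\le i\le3$. The cosets are distinct, so $H\cap\langle t_{w_i}\rangle=1$. For $n$ with $Hg_n\neq H$, the element $t_{w_{j-1}}^{m_{j-1}(n)}t_{w_j}^{-m_j(n)}$ of $H_{b_j}$ is nontrivial. So $\sigma$ contains a horizontal path.

The remaining assertions follow from Lemmas~\ref{lem:proper} and~\ref{lem:I}(4).
\end{proof}

\subsection{Higher degree}
Let $f$ be a CT for a polynomially growing $[\phi]$. We use these facts from \cite{FH11}. All vertices are fixed. Each non-fixed edge $E$ has a splitting $f(E)=E\cdot u$, where $u$ is a closed, completely split path in lower strata. Nielsen paths and exceptional paths cross only fixed and linear edges. These facts persist for the restriction of $f$ to an invariant subgraph.

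The \emph{degree} of $E$ is the degree of growth of the length of $f^n_\#(E)$. Suppose that the largest degree is $\delta\ge2$. Then no edge of degree $\delta$ occurs in any of the paths $u$. If $E$ has degree $\delta\ge3$, then an edge of degree $\delta-1$ is a term in the splitting of $u$.

Collapse all edges of degree less than $\delta$ in the universal cover. We obtain a $G$-tree $T$, as in \cite{Mac02}. The stabilizer of an edge $e$ is generated by the element $s_e$ with $q(s_e)=1$ which corresponds to the lift of $f$ fixing the initial vertex of $e$. Each $G_v$ is the mapping torus of a subgraph with smaller degrees. Let $T_v$ be the tree of $G_v$ given by this construction, or by Section~\ref{subsec:linear} in the linear case. The acylindricity in the next lemma is known \cite{KV}.

\begin{lem}\label{lem:terminal}
Let $v$ be the terminal vertex of an edge $e$ of $T$. Then $T_v$ is defined and $s_e$ is not elliptic on it. For every other edge $e'$ at $v$, we have $\langle s_e\rangle\cap\langle s_{e'}\rangle=1$. Consequently $G$ acts acylindrically on $T$.
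\end{lem}

\begin{proof}
We use induction on $\delta$. Let $\tilde f$ be the lift corresponding to $s_e$, and let $x$ be the terminal point of $e$ in the universal cover. The path from $x$ to $\tilde f^n(x)$ is $u\,f_\#(u)\cdots f^{n-1}_\#(u)$, without cancellation. If $\delta\ge3$, it crosses at least $n$ edges of $T_v$, so $s_e$ is not elliptic.

If $\delta=2$, the length of this path grows quadratically. In particular $u$ is not a Nielsen path, so the fiber of $G_v$ is non-abelian. It suffices to show that $s_e$ lies in no subgroup $F'\times\langle t'\rangle$ of $G_v$ with $F'\le F$ non-abelian and $q(t')=1$. Otherwise $\tilde f=a\tilde f'$, where $a\in F'$ and the lift $\tilde f'$ commutes with $F'$. Paths in the subgraph grow at most linearly. So two given non-commuting elements of $F'$ move $\tilde f'^n(x)$ by $O(n)$, which puts this point within distance $O(n)$ of $x$. The same then holds for $\tilde f^n(x)=a^n\tilde f'^n(x)$, a contradiction.

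If $s_e$ and $s_{e'}$ have a common nontrivial power, then both lie in the cyclic stabilizer of an axis in $T_v$, so $s_e=s_{e'}$. Then $\tilde f$ fixes the initial vertices of $e$ and $e'$. This gives a Nielsen path crossing $e$, which is impossible. Finally, in a path of three edges, the terminal vertex of the middle edge is shared with another edge. So the path has trivial stabilizer.
\end{proof}

\begin{prop}\label{prop:superlinear}
Suppose that every $H_v$ is undistorted in $G_v$, and that it is proper on $T_v$ whenever $v$ is the terminal vertex of an edge. Then $H$ is undistorted in $G$ and proper on $T$.
\end{prop}

\begin{proof}
For a vertex or edge $x$ of $T$, let $K_x\subset G$ be the set of elements which carry a fixed orbit representative to $x$. For $x$ in $T_H$, choose equivariantly an $H_x$-orbit $O_x\subset K_x$. These orbits are uniformly close to $H$. If $e$ is incident to $v$, then $O_e$ lies in a uniform neighbourhood of $O_v$.

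Let $e$ be an edge of $T_H$ with terminal vertex $v$, and let $z\in K_e$. Let $z'$ be a point of $O_v$, or of $K_{e'}$ for another edge $e'$ of $T_H$ at $v$. We claim that
\begin{equation}\label{eq:height}
d(z,O_e)\le C\,d(z,z')+C .
\end{equation}
If $H_e\ne1$, then $O_e$ is coarsely dense in $K_e$ and there is nothing to prove. Otherwise, map a neighbourhood of $K_v$ to $T_v$ by an orbit map, and project to the axis of $s_e$. The resulting map $\psi$ is coarsely Lipschitz, because $G_v$ is undistorted. It restricts to a quasi-isometry on $K_e$.

Since $H_v$ is proper and contains no power of $s_e$, its subtree meets the axis in a bounded set. So $\psi(O_v)$ is bounded. By Lemma~\ref{lem:terminal} and the acylindricity of $T_v$, the set $\psi(K_{e'})$ has uniformly bounded diameter, and it contains $\psi(O_{e'})$. Thus $\psi(z')$ is uniformly close to $\psi(O_e)$, and \eqref{eq:height} follows.

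Now let $h\in H$, and let $e_1,\dots,e_m$ be the geodesic from a base vertex $v_0$ of $T_H$ to $hv_0$. A geodesic of $G$ from $1$ to $h$ passes close to $K_{e_1},\dots,K_{e_m}$ in this order. So there are $z_i\in K_{e_i}$, together with $z_0\in O_{v_0}$ and $z_{m+1}=hz_0$, such that $\sum_i(d(z_i,z_{i+1})+1)\le C|h|_G+C$. By \eqref{eq:height}, each $z_i$ can be moved to a point $a_i\in O_{e_i}$ while keeping an inequality of this form. Consecutive points $a_i$ are close to a common orbit $O_v$, and $H_v$ is undistorted in $G$. Therefore $|h|_H\le C|h|_G+C$.

Finally, let $\sigma$ be a path with three edges. Let $e$ be its middle edge, and let $e'$ be the other edge at the terminal vertex of $e$. Fix $z\in K_e$ and $z'\in K_{e'}$. If $g\sigma\subset T_H$, then \eqref{eq:height} bounds $d(gz,H)$ independently of $g$. So $H$ is proper.
\end{proof}

\begin{thm}\label{thm:poly}
Let $[\phi]$ be polynomially growing and represented by a CT. Then $H$ is undistorted if and only if it has finite fusion, and in this case it has property \textup{(I)}. These conditions hold if and only if $H\cap M$ is undistorted for every conjugate $M$ of the mapping torus of a component of the subgraph of fixed and linear edges.
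\end{thm}

\begin{proof}
We use induction on $\delta$, and we add to the statement that an undistorted subgroup is proper on the tree of $G$ when this tree is defined. For $\delta\le1$, use Lemma~\ref{lem:I}(4) and Proposition~\ref{prop:linear}.

Let $\delta\ge2$. If $H$ is undistorted or has finite fusion, then so does every $H_v$, by Lemma~\ref{lem:cyclic}. Conversely, suppose that every $H_v$ has one of these two properties. By induction it has all the properties in the statement. By Proposition~\ref{prop:superlinear} and Lemma~\ref{lem:proper}, so does $H$.
\end{proof}

\section{The limit tree}\label{sec:tree}

\begin{conv}\label{conv}
In Sections~\ref{sec:tree}, \ref{sec:boundary} and~\ref{sec:gaps}, $[\phi]$ is represented by a CT whose top stratum grows exponentially, with Perron--Frobenius eigenvalue $\lambda$. We give $G$ the peripheral structure of Theorem~\ref{thm:ghosh} for the lamination of this stratum. We assume that $H\ne1$ has finite fusion, and that $H\cap P$ has property (I) in $P$ for every conjugate $P$ of a peripheral subgroup.
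\end{conv}

\subsection{The transition graph}
Collapse the lower strata in the universal cover. We obtain an $F$-tree $\cT_0$ with trivial edge stabilizers, and a map $f_0$ with $f_0(ax)=\phi(a)f_0(x)$. Every iterate of $f_0$ maps each edge homeomorphically to an edge path, and the transition matrix is primitive. Let
\[
\cT=G\times_F\cT_0,\qquad f(g,x)=(gt,f_0(x)).
\]
The forest $\cT$ has one tree at each \emph{level} $q(g)\in\Z$. The map $f$ is $G$-equivariant and raises levels by one. The group $G$ acts freely on the edges of $\cT$, with finitely many orbits.

The \emph{children} of an edge $e$ are the edges of $f(e)$. Its \emph{descendants} are the edges of the paths $f^k(e)$, for $k\ge0$. The \emph{transition graph} $\cD$ has the edges of $\cT$ as vertices, with an arrow from each edge to each of its children. It is locally finite.

Let $V$ be the set of vertices of $\cT$ modulo the relation $v\sim f(v)$. Let $\mathcal K$ be the graph with vertex set $V$ and with the same edges as $\cT$. It is connected, and $f(e)$ is a path in $\mathcal K$ with the same endpoints as $e$. The stabilizer of each point of $V$ contains an element outside $F$.

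\subsection{The tree}
Let $T_\infty$ be the forward limit $\mathbb R$-tree of $f_0$ with respect to the Perron--Frobenius metric. We use the following standard facts \cite{GJLL98,GL95,HM20}; see also \cite[Section~3.1]{DGGMU}.
\begin{enumerate}
\renewcommand{\labelenumi}{(T\arabic{enumi})}
\item Each $g\in G$ acts on $T_\infty$ as a homothety of ratio $\lambda^{-q(g)}$. There is an equivariant surjection $\pi\colon\cT\to T_\infty$ with $\pi\circ f=\pi$. A path is \emph{legal} if $\pi$ is injective on it. All paths $f^k(e)$ are legal.
\item If $x,y$ are at level $n$, then $\pi([x,y])$ lies within distance $C\lambda^{-n}$ of $[\pi x,\pi y]$.
\item Arc stabilizers are trivial. There are finitely many $F$-orbits of branch points and of directions at branch points.
\item The nontrivial point stabilizers in $F$ form the nonattracting subgroup system. So the conjugates of the peripheral subgroups are the $G$-stabilizers of these points.
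\end{enumerate}
Write $|e|$ for the length of $\pi(e)$. It is comparable to $\lambda^{-n}$ at level $n$. Fix $\kappa$ such that $|e|\le\kappa|e'|$ for every child $e'$ of $e$. Two arcs \emph{overlap} if they share a nondegenerate arc. We also apply this word to edges, through $\pi$.

\begin{lem}\label{lem:overlap}
\begin{enumerate}
\item Two legal paths of level $n$ whose images contain an arc $\beta$ coincide over all points of $\beta$ at distance more than $C\lambda^{-n}$ from its ends.
\item Two edges of level $n$ which overlap in length at least $\epsilon\lambda^{-n}$ have a common descendant within a number of generations depending only on $\epsilon$. Hence the number of edges of level $n$ which overlap an arc of length at most $L\lambda^{-n}$ by this amount is bounded in terms of $\epsilon$ and $L$.
\item For each $L$ there is $M$ such that, for every arc $\beta$, at most $M$ edges $a$ satisfy the following: $a$ overlaps $\beta$, we have $|a|\le|\beta|\le L|a|$, and $a$ is a descendant of an edge whose image contains $\beta$.
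\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\sigma,\sigma'$ be the paths, and let $x\in\sigma\setminus\sigma'$ lie over $\beta$. One half of $\sigma$ is separated from $\sigma'$ by $x$. Take $y$ in this half over an end of $\beta$, and take $y'\in\sigma'$ with $\pi y'=\pi y$. Then $x\in[y,y']$, so $\pi x$ is close to that end by (T2).

(2) Apply (1) to iterates of the two edges. For the second statement, cut the arc into pieces of length $\epsilon\lambda^{-n}/2$. Edges which contain the same piece are at bounded distance in $\cD$.

(3) Boundedly many levels occur. By (2), boundedly many edges $a$ overlap $\beta$ in length at least $|a|/2$. For any other $a$, the arc $\beta$ extends beyond an endpoint $v$ of $a$ by at least $|a|/2$. By (2), there are boundedly many possibilities for the next edge of the legal path, and hence for $v$.

The initial germ of $\pi(a)$ at $\pi(v)$ is determined by $\beta$. So it remains to bound the number of edges at $v$ with a given germ. Let $Df$ send an oriented edge to the first edge of its image. Two edges at $v$ with the same germ are identified by some power of $Df$. On the finite set of $G$-orbits of oriented edges, $Df$ is injective after a fixed number $k_0$ of steps. It never identifies two distinct edges in the same orbit, since $G$ acts freely. So the two edges are identified by $Df^{k_0}$, and they are at bounded distance in $\cD$.
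\end{proof}

Let $\cV=\pi(V)\subset T_\infty$.

\begin{lem}\label{lem:subdivide}
After subdividing $\cT$ at finitely many periodic orbits, the set $\cV$ contains all branch points. Moreover, if $y\in\cV\cap\pi(e)$, then $y$ is the image of a vertex of $f^j(e)$ for all large $j$.
\end{lem}

\begin{proof}
Let $x\in e$ map to a branch point $b$, and suppose that no $f^j(x)$ is a vertex. Let $e_j$ be the edge containing $f^j(x)$, and let $\eta$ be a direction of $\pi(e)$ at $b$. For infinitely many $j$, the part of $e_j$ in direction $\eta$ contains a whole child of $e_j$.

By (T3), we may assume that $(b,\eta)$ belongs to a fixed finite set, and we may fix $g$ with $q(g)>0$ which preserves $b$ and $\eta$. There is a $g$-invariant ray from $b$ in direction $\eta$. Translate the edges $e_j$ just found by powers of $g$ to levels in $[0,q(g))$. For large $j$, they overlap a fixed initial segment of the ray by a definite amount. By Lemma~\ref{lem:overlap}(2), only finitely many edges arise. So, modulo $G$, the orbit of $x$ ends in one of finitely many periodic orbits. We subdivide at these. This proves the lemma for branch points.

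Now let $y=\pi(v)$ be a point of valence two in the interior of $\pi(e)$. By primitivity, $v$ is an interior vertex of a legal path $\sigma$. The images of $\sigma$ and $e$ share a neighbourhood of $y$. By Lemma~\ref{lem:overlap}(1), their iterates eventually coincide over $y$.
\end{proof}

From now on we assume that this subdivision has been made.

\section{Sets with few exits}\label{sec:boundary}

For $S\subset H\bs\cD$, an \emph{exit} of $S$ is an element of $S$ which has a child outside $S$.

\begin{prop}\label{prop:exits}
Fix finitely many components of $H\bs\cD$. For every $B$ there is $C$ such that every finite subset of their union with at most $B$ exits has at most $C$ elements.
\end{prop}

The group $G$ permutes the components of the undirected graph $\cD$ transitively. Fix a component $\cD_0$ and let $G'$ be its stabilizer. It acts freely and cofinitely on $\cD_0$. The proof of Proposition~\ref{prop:exits} has two cases, according to the size of the groups $G'_v=G'\cap G_v$ for $v\in V$. The next lemma, a version of the Hopf argument, handles one of them.

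\begin{lem}\label{lem:oneend}
Suppose that $G'_v$ is cyclic for every $v\in V$. Let $L\le G'$ fix a point $b\in T_\infty$. Then every subset of $L\bs\cD_0$ with finite boundary is finite or cofinite.
\end{lem}

\begin{proof}
Suppose that $v\in V$ is an endpoint of an edge of $\cD_0$. Then $G'_v$ has finitely many orbits on the edges of $\cD_0$ at $v$. These edges occur at infinitely many levels and $G'_v$ is cyclic, so there are finitely many at each level. Hence there are finitely many $G'$-orbits of pairs of consecutive edges in the paths $f^k(e)$, for $e\in\cD_0$. In particular, such consecutive edges are at uniformly bounded distance in $\cD$.

Lift the subset to $\cD_0$. It divides $\cD_0$ into two \emph{sides}. Let $X$ be the set of endpoints of the boundary arrows, which is finite modulo $L$. Choose $R$ such that $d(b,\pi(a))\le R|a|$ for all $a\in X$. Call an edge $a\in\cD_0$ \emph{remote} if $d(b,\pi(a))>R|a|$. Descendants of remote edges are remote. Every edge has a remote descendant within boundedly many generations. So it suffices to show that all remote edges lie on one side, because the other side is then within bounded distance of $X$.

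\smallskip
\textit{Step 1: remote edges $a,a'$ in the same direction $\zeta$ at $b$ lie on the same side.} Since $\cD_0$ is connected, $a$ and $a'$ are joined by a sequence of edges of $\cD_0$ in which consecutive edges overlap. Whenever the sequence leaves $\zeta$ and comes back, the two edges involved contain the germ of $\zeta$ at $b$. So they overlap inside $\zeta$. We thus obtain a sequence of arcs in $\zeta$, at positive distance from $b$, such that each arc lies in an edge of $\cD_0$ and consecutive arcs overlap.

Pass to descendants at a very high level. Consecutive edges along one arc are joined by short paths in $\cD$, and these consist of remote edges. Overlapping arcs share an edge, by Lemma~\ref{lem:overlap}(1). So $a$ and $a'$ are joined by a path of remote edges.

\smallskip
\textit{Step 2: if an edge $e\in\cD_0$ contains the germs of two directions $\zeta,\zeta'$ at $b$, then the remote edges in $\zeta$ and in $\zeta'$ lie on the same side.} Consider the ancestors $\hat e$ of $e$, $k$ generations back, such that $\pi(e)$ lies in the middle third of $\pi(\hat e)$. By primitivity, their number tends to infinity with $k$. Each of them has remote descendants in $\zeta$ and in $\zeta'$ within $k_1$ generations, where $k_1$ does not depend on $k$.

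The edges which have a descendant in $X$ within $k_1$ generations form finitely many $L$-orbits. By (T3), each orbit has at most two edges at a given level which contain the germ of $\zeta$. So some $\hat e$ lies in none of these orbits. It joins remote edges in $\zeta$ and $\zeta'$ without meeting $X$.

\smallskip
A sequence of overlapping edges can change direction at $b$ only inside an edge as in Step~2. So the two steps prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exits}]
Let $l$ and $w$ be the two positive Perron--Frobenius eigenvectors, regarded as $G$-invariant functions on edges. Give the arrow $e\to e'$ the weight $w(e)l(e')$. At every vertex of $\cD$, the incoming and outgoing weights are equal. So the arrows entering a finite set $S\subset H\bs\cD$ have the same total weight as those leaving it. Thus, after changing $B$, we may assume that $S$ has at most $B$ boundary arrows in total.

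\smallskip
\textit{Case 1: some $G'_v$ is not cyclic.} Then $G'_v$ lies in a conjugate $P$ of a peripheral subgroup. Choose a finitely generated non-cyclic $\Omega\le G'_v$. The group $G'$ fixes no point of $T_\infty$, since it is cofinite on $\cD_0$ and the ratio $d(b,\pi(a))/|a|$ is unbounded on $\cD_0$ for every $b$. So we can choose $\gamma\in G'\setminus P$.

Fix $e_0\in\cD_0$ and let $S_0=\{Hg: Hge_0\in S\}$. Then $|S|\le C(|S_0|+B)$, and $|\partial_{G'}S_0|$ is bounded in terms of $B$. By Convention~\ref{conv} and Lemma~\ref{lem:I}(3), the action of $\Omega$ on $H\bs G$ has property (I). Apply it to $S_0$ and to $S_0\gamma$. All but boundedly many points of $S_0$ are fixed by $a$ and by $\gamma a'\gamma^{-1}$, for some $a,a'$ in a fixed finite subset of $\Omega\setminus\{1\}$. Since $P$ is malnormal, each of the finitely many groups $\langle a,\gamma a'\gamma^{-1}\rangle$ contains a loxodromic element. By \eqref{eq:fix}, it fixes finitely many points. So $|S|$ is bounded.

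\smallskip
\textit{Case 2: every $G'_v$ is cyclic.} Suppose that there are sets $S_n$ with at most $B$ boundary arrows and $|S_n|\to\infty$. After passing to a subsequence, each boundary arrow is either independent of $n$ or leaves every finite set.

Suppose that one leaves every finite set, staying at bounded distance from the points $Hg_ne_0$. Pass to a subsequence so that the groups $g_n^{-1}Hg_n\cap G'$ converge pointwise to a group $L$, and the pointed sets $S_n$ converge to $S_\infty\subset L\bs\cD_0$. Every element of $L$ fixes infinitely many of the points $Hg_n$. By \eqref{eq:fix}, $L$ has no loxodromic element, so it fixes a point of $T_\infty$.

By Lemma~\ref{lem:oneend}, $S_\infty$ is finite or cofinite. Hence, for large $n$, we can remove from $S_n$, or add to it, a set of bounded size so that this boundary arrow disappears and no new one appears. After finitely many such steps, the boundary of $S_n$ is independent of $n$. Only finitely many subsets of the given components have a given finite boundary. This contradicts $|S_n|\to\infty$.
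\end{proof}

\section{Models and gaps}\label{sec:gaps}

Fix generators $h_1,\dots,h_k$ of $H$, a vertex $o\in V$, and a nontrivial edge path in $\mathcal K$ from $o$ to each $h_io$. Subdivide the Cayley graph of $H$ according to these paths. We obtain an $H$-graph $Y_0$ with an equivariant graph map $p\colon Y_0\to\mathcal K$. The arcs $\pi(p(\varepsilon))$, for the edges $\varepsilon$ of $Y_0$, are called \emph{sheets}. Their union is an $H$-invariant subtree $\tau\subset T_\infty$. Every arc in $\tau$ is covered by finitely many sheets.

\begin{defn}
A \emph{node} is a branch point of $\tau$ or an endpoint of a sheet. A \emph{gap} is a maximal open arc of $\tau$ without nodes.

An arc $I\subset\tau$ is \emph{saturated} if it lies in $\pi(e)$ for some edge $e$ and its endpoints lie in no gap. The descendants $a$ of $e$ with $\pi(a)\subset I$ are then called \emph{tiles}. A tile $a$ is \emph{$L$-thin} if it overlaps no gap of length at least $L|a|$.
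\end{defn}

A saturated arc contains every gap that it overlaps. Sheets and closures of gaps are saturated.

\begin{thm}\label{thm:gaps}
There are finitely many $H$-orbits of gaps. For every $L$, there are finitely many $H$-orbits of $L$-thin tiles.
\end{thm}

\subsection{The models}
We construct connected $H$-graphs $Y_n$ with finitely many orbits of edges and with equivariant graph maps $p\colon Y_n\to\mathcal K$. We call $p(a)$ the \emph{label} of $a$, and we write $\pi(a)$ and $|a|$ for $\pi(p(a))$ and $|p(a)|$. Some edges $a$ of $Y_n$ are \emph{split}. They come with a path $f(a)$ in $Y_n$ which has the same endpoints as $a$ and has label $f(p(a))$. The others are \emph{frontier edges}. In $Y_0$ no edge is split.

To obtain $Y_{n+1}$, first split every frontier edge of $Y_n$ by attaching a new path, equivariantly. Then perform equivariant Stallings folds \cite{Sta83} until no two oriented edges have the same label and the same initial vertex. This terminates, since each fold reduces the number of orbits of edges. An edge of $Y_{n+1}$ is split if one of its preimages is. Its path is well defined, because $Y_{n+1}$ is folded.

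Children and descendants in $Y_n$ are defined as before. Every edge of $Y_n$ is a descendant of the image of an edge of $Y_0$. Call a vertex of $Y_n$ \emph{free} if its stabilizer is trivial, and \emph{initial} if it is the image of a vertex of $Y_0$.

\begin{lem}\label{lem:euler}
The number of orbits of frontier edges of $Y_n$ exceeds the number of orbits of free vertices by at most $k$.
\end{lem}

\begin{proof}
Attach a $2$-cell along $a\overline{f(a)}$ for each split edge $a$, and tensor the chain complex with $\DD$ over $H$. Only the free vertices contribute in degree zero. The homology vanishes in degree zero by connectedness, and in degree two by \eqref{eq:inj}. So the difference in the statement is the dimension of the first homology.

For $Y_0$ this dimension is $k-1$. Splitting an edge does not change it. A fold is surjective on $1$-cycles, because the boundary of the difference of the two folded edges generates the kernel on $0$-chains. Finally, $2$-cells map to $2$-cells. So the dimension never increases.
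\end{proof}

Let $y$ be a free vertex and let $a$ be an oriented edge starting at $y$. Pass repeatedly from $a$ to its first child. This process ends at a frontier edge. Otherwise two of these edges would lie in one orbit, and a nontrivial element would fix $y$.

If $y$ is not initial, it is an interior vertex of some path $f(a')$. The two edges of this path at $y$ have distinct germs in $T_\infty$. So there are at least two frontier edges at $y$. Call $y$ \emph{ordinary} if it is free, is not initial, and has exactly two frontier edges. A \emph{chain} is a maximal path of frontier edges whose interior vertices are ordinary.

\begin{lem}\label{lem:chains}
\begin{enumerate}
\item If a descendant of an edge $\varepsilon$ of $Y_0$ belongs to a chain $\beta$, then $\beta$ consists of consecutive descendants of $\varepsilon$. In particular $\pi(\beta)$ is an arc in the sheet $\pi(\varepsilon)$.
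\item The number of orbits of chains in $Y_n$ is bounded independently of $n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $a\in\beta$ be a descendant of $\varepsilon$ with an ordinary endpoint $y$. Since $y$ is not an endpoint of $\varepsilon$, it is interior to $f(a')$ for a descendant $a'$ of $\varepsilon$ which is an ancestor of $a$. The edge of $f(a')$ on the other side of $y$ leads to a frontier edge at $y$ different from $a$. This is the next edge of $\beta$. Now repeat.

(2) The stabilizer of $\beta$ preserves the arc $\pi(\beta)$, so it is trivial. Hence the edges of $\beta$ lie in distinct orbits, and $\beta$ is finite. Let $N$ be the number of orbits of chains, $m$ the number of orbits of vertices of $Y_0$, and $r$ the number of orbits of free vertices which are not ordinary. Lemma~\ref{lem:euler} gives $N\le k+r$. At least $r-m$ of those orbits have valence at least three in the frontier, so $3(r-m)\le2N$. Therefore $N\le3(k+m)$.
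\end{proof}

Fix $L\ge\kappa$. An edge $a$ of $Y_n$ is \emph{$L$-thick} if it has a descendant in a chain of length at least $L|a|$, where lengths are measured in $T_\infty$. Let $S_n(L)\subset H\bs\cD$ be the finite set of orbits of labels of the edges that are not $L$-thick.

\begin{lem}\label{lem:Sn}
The cardinality of $S_n(L)$ is bounded independently of $n$.
\end{lem}

\begin{proof}
An exit of $S_n(L)$ is the label of an edge $a$ which is not thick, and which is either a frontier edge or has a thick child. In both cases $a$ has a descendant in a chain $\beta$ with $|a|\le|\beta|<L|a|$. By Lemmas~\ref{lem:chains} and~\ref{lem:overlap}(3), the number of exits is bounded independently of $n$. All the sets $S_n(L)$ lie in the components of $H\bs\cD$ that contain labels of $Y_0$. Apply Proposition~\ref{prop:exits}.
\end{proof}

The next lemma shows that the chains eventually detect every node.

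\begin{lem}\label{lem:limit}
Let $\varepsilon$ be an edge of $Y_0$. Suppose that, for infinitely many $n$, there are chains $\beta_n$ of $Y_n$ made of descendants of $\varepsilon$, and that the arcs $\pi(\beta_n)$ converge to an arc $\beta$. Then the interior of $\beta$ contains no node.
\end{lem}

\begin{proof}
Suppose that $z$ is such a node. There is an edge $\varepsilon'$ of $Y_0$ whose sheet contains $z$ but contains no neighbourhood of $z$ in $\beta$. Choose a path in $Y_0$ which begins with $\varepsilon$ and ends with $\varepsilon'$. For large $j$, the level $j$ descendants of its labels form a path in one tree of $\cT$. Choose vertices $u$ and $u'$ of this path, on the parts coming from $\varepsilon$ and $\varepsilon'$, which map within distance $C\lambda^{-j}$ of $z$.

For large $n$, this path lifts to $Y_n$. As $Y_n$ is folded, the lifts of $u$ and $u'$ are joined by a path $\sigma$ whose label is the geodesic $[u,u']$. By (T2), $\pi(\sigma)$ lies within distance $C\lambda^{-j}$ of $z$. Fix $j$ so that this is much less than the distance from $z$ to the ends of $\beta$, and then take $n$ large.

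The first vertex of $\sigma$ is an interior vertex of $\beta_n$. We claim that all its vertices are. Let $a$ be an edge of $\sigma$ which starts at an interior vertex of $\beta_n$. It is a descendant of some edge $\varepsilon_1$ of $Y_0$. Passing to first children leads from $a$ to an edge of $\beta_n$. By Lemma~\ref{lem:chains}(1), $\beta_n$ consists of consecutive descendants of $\varepsilon_1$. Since $\pi(a)$ is a short subarc of $\pi(\varepsilon_1)$ near $z$, the other endpoint of $a$ is also an interior vertex of $\beta_n$. This proves the claim.

So a descendant of $\varepsilon'$ starts at an interior vertex of $\beta_n$. As before, $\pi(\beta_n)\subset\pi(\varepsilon')$. This contradicts the choice of $\varepsilon'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gaps}}
We may assume that $L\ge\kappa$. A \emph{sheet edge} is a descendant of the label of an edge of $Y_0$.

\smallskip
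\textit{Step 1: there are finitely many orbits of $L$-thin sheet edges.} Let $a$ be one, descended from the label of $\varepsilon$. Within boundedly many generations, it has a descendant $a'$ whose image lies in the interior of $\pi(a)$. Every gap whose closure meets $\pi(a')$ overlaps $a$. So it has length less than $L'|a'|$, where $L'$ depends only on $L$.

For large $n$, consider the descendant of $\varepsilon$ in $Y_n$ which corresponds to $a'$. Suppose that it is $L'$-thick for infinitely many $n$. A subsequence of the associated chains converges to an arc of length at least $L'|a'|$ which meets $\pi(a')$. By Lemma~\ref{lem:limit}, this arc lies in the closure of a gap, a contradiction. Thus $Ha'\in S_n(L')$ for all large $n$. By Lemma~\ref{lem:Sn}, only boundedly many orbits $Ha'$ have this property. Step~1 follows.

\smallskip
\textit{Step 2: there are finitely many orbits of gaps.} Each gap $\gamma$ lies in a sheet, so it contains a sheet edge of length comparable to $|\gamma|$. This edge is $L$-thin for a uniform $L$, and it determines $\gamma$.

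\smallskip
\textit{Step 3: there are finitely many orbits of $L$-thin tiles.} Children of tiles are tiles. Suppose that an $L$-thin tile $a$ has a child which is not $L$-thin. Then $a$ overlaps a gap $\gamma$ with $|a|\le|\gamma|<L|a|$, and $\gamma$ lies in the saturated arc. By Step~2 and Lemma~\ref{lem:overlap}(3), such tiles $a$ form finitely many orbits, say $B$.

Now let $a$ be any $L$-thin tile. Let $W(a)\subset H\bs\cD$ be the set of orbits of the edges reached from $a$ by directed paths of $L$-thin tiles. We claim that $W(a)$ is finite. The arc $\pi(a)$ is covered by finitely many sheets. So every sufficiently deep descendant $a_1$ of $a$ overlaps a sheet edge of the same level by a definite proportion. By Lemma~\ref{lem:overlap}(2), a descendant of $a_1$ within boundedly many generations is a sheet edge. If $a_1$ is $L$-thin, then this sheet edge is $L'$-thin, with $L'$ depending only on $L$. The claim follows from Step~1.

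The same argument shows that $W(a)$ lies in a component of $H\bs\cD$ which contains a label of $Y_0$. Any finite union of sets $W(a)$ has at most $B$ exits. By Proposition~\ref{prop:exits}, these unions have bounded size. \qed

\subsection{The ends of the gaps}

\begin{lem}\label{lem:ends}
The endpoints of all gaps lie in $\cV$. There is $L_0$ such that the following holds. If $\gamma\subset\pi(e)$ is a gap, and $a$ is a descendant of $e$ which overlaps $\gamma$ and satisfies $|\gamma|\ge L_0|a|$, then $\pi(a)$ lies in the closure of $\gamma$.
\end{lem}

\begin{proof}
Let $\mathcal N$ be the set of edges $a$ which overlap a gap $\gamma'$, satisfy $|a|\le|\gamma'|\le\kappa|a|$, and descend from an edge whose image contains $\gamma'$. By Theorem~\ref{thm:gaps} and Lemma~\ref{lem:overlap}(3), $\mathcal N$ is finite modulo $H$.

Suppose that an endpoint $b$ of a gap $\gamma$ is not in $\cV$. Then $b$ is not a node, so nodes accumulate at $b$ from the side opposite to $\gamma$. Call this the outer side. Fix a sheet containing $\gamma$, and let $e_j$ be its edge of level $j$ containing $b$. We claim that infinitely many $e_j$ lie in one $H$-orbit.

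This is clear if infinitely many lie in $\mathcal N$. So suppose that none does for $j\ge j_0$. Then a gap which overlaps $e_j$ and has length at least $|e_j|$ also has length at least $|e_{j_0}|$. There are at most two such gaps, and any of them other than $\gamma$ is at positive distance from $b$. Thus, for large $j$, all gaps on the outer side which overlap $e_j$ are shorter than $|e_j|$. For infinitely many $j$, the outer part of $e_j$ contains a whole child. This child is $\kappa$-thin, so the claim follows from Theorem~\ref{thm:gaps}.

We therefore find $h\in H$ with $he_j=e_{j'}$ and $j<j'$ large, which matches the inner endpoints. These endpoints lie in $\gamma$, so $h\gamma=\gamma$. This is impossible, because $q(h)\ne0$.

For the second statement, note that $a$ has an ancestor in $\mathcal N$ which overlaps $\gamma$ and has length comparable to $|\gamma|$. Modulo $H$ there are finitely many such pairs of an edge and a gap. By Lemma~\ref{lem:subdivide}, after boundedly many generations no descendant of this ancestor has an endpoint of $\gamma$ in the interior of its image.
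\end{proof}

\section{Relative quasiconvexity and the main theorem}\label{sec:main}

\subsection{An exponentially growing top stratum}
Assume Convention~\ref{conv}. We enlarge the peripheral structure so that it consists of the stabilizers of representatives of the finitely many orbits in $\cV$. By (T3), the new subgroups are maximal cyclic, loxodromic, and pairwise not commensurable up to conjugacy. So $G$ remains relatively hyperbolic \cite[Corollary~1.7]{Osi06b}.

\begin{prop}\label{prop:relqc}
The subgroup $H$ is relatively quasiconvex for this structure.
\end{prop}

\begin{proof}
\textit{Claim.} If $h,h'\in H$ are at distance $\ell$ in $\widehat G$, then they are joined by a path in $\widehat G$ whose vertices lie within $d$-distance $C$ of $H$, and which has at most $C(\ell+1)$ vertices with each value of $q$.

\smallskip
Write $x=\pi(o)$. Each generator, and each element of a peripheral subgroup, moves $x$ to a point joined to $x$ by boundedly many arcs $\pi(e)$. So the segment $[hx,h'x]\subset\tau$ is covered by at most $C(\ell+1)$ such arcs. Their intersections with the segment have endpoints in $\cV$, by Lemma~\ref{lem:subdivide}. Cut the segment at these endpoints. If a cut point lies in a gap, then that gap lies in the segment, since $hx$ and $h'x$ are nodes. In this case we replace all cut points in the gap by its two endpoints. By Lemma~\ref{lem:ends}, the segment is now a concatenation of at most $C(\ell+1)$ saturated arcs with endpoints in $\cV$.

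Let $I\subset\pi(e)$ be one of them. By Lemma~\ref{lem:subdivide}, $I$ is the concatenation of finitely many \emph{maximal tiles}, that is, tiles which have no parent in $I$ among the descendants of $e$. The parent of a maximal tile other than $e$ has an endpoint of $I$ in the interior of its image. So there are boundedly many maximal tiles at each level.

Every maximal tile $a$ is $\kappa L_0$-thin. Otherwise $a$ overlaps a gap $\gamma\subset I$ with $|\gamma|\ge\kappa L_0|a|$. Then $a\ne e$, and Lemma~\ref{lem:ends} puts the parent of $a$ inside the closure of $\gamma$. This contradicts maximality.

Thus $hx$ and $h'x$ are joined by a sequence of edges in which consecutive edges share an endpoint in $\cV$. At most $C(\ell+1)$ of them lie at each level. By Theorem~\ref{thm:gaps}, they belong to a fixed finite set of $H$-orbits. Write each edge as $ge_i$, with $e_i$ a representative of a $G$-orbit. Then $g$ is uniformly close to $H$, and $q(g)$ is the level of the edge up to a bounded error. Consecutive elements $g$ are joined in $\widehat G$ by one peripheral edge and two paths of bounded $d$-length. This proves the claim.

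\smallskip
We finish with the usual argument for the stability of quasi-geodesics. Take a geodesic of $\widehat G$ between points of $H$. Let $y$ be a vertex on it at maximal $d$-distance $D$ from $H$. Let $y_-$ and $y_+$ be the vertices at distance $3D$ from $y$ along the geodesic, or its endpoints if these are closer. Join $y_\pm$ to points $h_\pm\in H$ by $d$-geodesics of length at most $D$, taking these to be trivial at the endpoints. The nontrivial ones stay at distance at least $2D$ from $y$.

The distance from $h_-$ to $h_+$ in $\widehat G$ is at most $8D$. Join them by the path of the claim. Since $q$ is Lipschitz, Lemma~\ref{lem:floyd} gives
\[
\frac12\le2(D+1)\,\theta^{2D}+C(8D+1)\sum_{n\in\Z}\theta^{\max\{D-C,\ |n|/C\}}.
\]
The right-hand side tends to zero as $D\to\infty$. So $D$ is bounded.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $G=F\rtimes_\phi\Z$ with $F$ free of finite rank, and let $H\le G$ be finitely generated. Then $H$ is undistorted if and only if it has finite fusion. In this case $H$ has property \textup{(I)}.
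\end{thm}

\begin{proof}
We use induction on the rank of $F$. By Lemmas~\ref{lem:index} and~\ref{lem:I}(3), we may replace $\phi$ by a power and assume that it is represented by a CT. If $[\phi]$ grows polynomially, apply Theorem~\ref{thm:poly}. Otherwise, give $G$ a peripheral structure as in Theorem~\ref{thm:ghosh}. We use the lamination of the top stratum if that stratum grows exponentially. The theorem holds for the peripheral subgroups by induction, and trivially for cyclic groups.

By Lemma~\ref{lem:peripheral}, it suffices to show that each of the two conditions makes $H$ relatively quasiconvex, possibly after adding cyclic peripheral subgroups. For undistorted subgroups this was recalled in Section~\ref{subsec:relhyp}. So suppose that $H$ has finite fusion.

Suppose first that the top stratum grows exponentially. The groups $H\cap P$ are finitely generated by Lemma~\ref{lem:howson}, and they have finite fusion by Lemma~\ref{lem:peripheral}(1). By induction they have property (I). So Convention~\ref{conv} holds, and Proposition~\ref{prop:relqc} applies.

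Otherwise the top stratum is a single edge. It defines an action of $G$ on a tree as in Lemma~\ref{lem:cyclic}, whose vertex groups have fibers of smaller rank. Each $H_v$ is finitely generated and has finite fusion in $G_v$. By induction it is undistorted in $G_v$, and hence in $G$. So it is relatively quasiconvex. By Lemma~\ref{lem:combination}, so is $H$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:height} and~\ref{cor:swarup}]
If $H$ has finite height, then $\Fix(c)$ is finite for all $c\ne1$. So $H$ has finite fusion, which gives Corollary~\ref{cor:height}.

For Corollary~\ref{cor:swarup}, one implication is in \cite{GMRS98}. For the other, we may pass to a subgroup of finite index and assume that $\Gamma$ is free-by-cyclic. By \cite{Lin25b}, $\Gamma$ is a quasiconvex subgroup of a hyperbolic group $G=F\rtimes\Z$ with $F$ of finite rank. By Theorem~\ref{thm:main}, $\Gamma$ has finite fusion in $G$. A finitely generated subgroup of finite height in $\Gamma$ has finite fusion in $\Gamma$, and hence in $G$. So it is undistorted in $G$, and therefore in $\Gamma$.
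\end{proof}

\section{Examples}\label{sec:examples}

The distortion in the first two examples is known. We exhibit the conjugacy classes which detect it.

\begin{exmp}[The fiber]
Two elements of $F$ are conjugate in $G$ exactly when their $F$-classes lie in one $\phi$-orbit. So $F$ has finite fusion if and only if every conjugacy class is periodic, that is, if and only if $[\phi]$ has finite order. When $\phi$ is the identity and $F\ne1$, the fiber is undistorted and has infinite height. Thus finite fusion cannot be replaced by finite height in Theorem~\ref{thm:intro}.
\end{exmp}

\begin{exmp}[The hydra subgroup]
Let $G=\langle a,b,t\mid tat^{-1}=a,\ tbt^{-1}=ba\rangle$. The elements $u=at^{-1}$ and $y=bt^{-1}$ freely generate a subgroup $H$ with exponential distortion \cite{DR13}. The element $t$ commutes with $u$ and with $yuy^{-1}$. The element $at=y^{-1}ty$ commutes with $u$ and with $y^{-1}uy$. Since $u=t^{-2}(at)$, the identity \eqref{eq:twist} becomes
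\[
t^{-2n}\,(yuy^{-1}\cdot y^{-1}uy)\,t^{2n}=yuy^{-1}\,u^n\,y^{-1}uy\,u^{-n}.
\]
For $n\ge1$, the words on the right are cyclically reduced and have different lengths. So one conjugacy class of $G$ contains infinitely many conjugacy classes of $H$.
\end{exmp}

\begin{thebibliography}{DGGMU}

\bibitem[Ago04]{Ago04} I.~Agol, \emph{Tameness of hyperbolic $3$-manifolds}, arXiv:math/0405568.

\bibitem[Bes]{Bes} M.~Bestvina, \emph{Questions in geometric group theory}, problem list.

\bibitem[Bon86]{Bon86} F.~Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension $3$}, Ann. of Math. 124 (1986).

\bibitem[BDR13]{BDR13} N.~Brady, W.~Dison and T.~Riley, \emph{Hyperbolic hydra}, Groups Geom. Dyn. 7 (2013).

\bibitem[CG06]{CG06} D.~Calegari and D.~Gabai, \emph{Shrinkwrapping and the taming of hyperbolic $3$-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Can96]{Can96} R.~Canary, \emph{A covering theorem for hyperbolic $3$-manifolds and its applications}, Topology 35 (1996).

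\bibitem[DR13]{DR13} W.~Dison and T.~Riley, \emph{Hydra groups}, Comment. Math. Helv. 88 (2013).

\bibitem[DGGMU]{DGGMU} S.~Dowdall, Y.~Guerch, R.~Gupta, J.~P.~Mutanguha and C.~Uyanik, \emph{Depth of free-by-cyclic groups}, arXiv:2602.10433.

\bibitem[DT17]{DT17} S.~Dowdall and S.~Taylor, \emph{The co-surface graph and the geometry of hyperbolic free group extensions}, J. Topol. 10 (2017).

\bibitem[FH99]{FH99} M.~Feighn and M.~Handel, \emph{Mapping tori of free group automorphisms are coherent}, Ann. of Math. 149 (1999).

\bibitem[FH11]{FH11} M.~Feighn and M.~Handel, \emph{The recognition theorem for $\mathrm{Out}(F_n)$}, Groups Geom. Dyn. 5 (2011).

\bibitem[GJLL98]{GJLL98} D.~Gaboriau, A.~Jaeger, G.~Levitt and M.~Lustig, \emph{An index for counting fixed points of automorphisms of free groups}, Duke Math. J. 93 (1998).

\bibitem[GL95]{GL95} D.~Gaboriau and G.~Levitt, \emph{The rank of actions on $\mathbb R$-trees}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).

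\bibitem[GP13]{GP13} V.~Gerasimov and L.~Potyagailo, \emph{Quasi-isometric maps and Floyd boundaries of relatively hyperbolic groups}, J. Eur. Math. Soc. 15 (2013).

\bibitem[Gho23]{Gho23} P.~Ghosh, \emph{Relative hyperbolicity of free-by-cyclic extensions}, Compos. Math. 159 (2023).

\bibitem[GMRS98]{GMRS98} R.~Gitik, M.~Mitra, E.~Rips and M.~Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem[HM20]{HM20} M.~Handel and L.~Mosher, \emph{Subgroup decomposition in $\mathrm{Out}(F_n)$}, Mem. Amer. Math. Soc. 264 (2020).

\bibitem[Hru10]{Hru10} G.~C.~Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).

\bibitem[JZL25]{JZL25} A.~Jaikin-Zapirain and M.~Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. 201 (2025).

\bibitem[KL24]{KL24} D.~Kielak and M.~Linton, \emph{Virtually free-by-cyclic groups}, Geom. Funct. Anal. 34 (2024).

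\bibitem[KV]{KV} M.~Kudlinska and M.~Valiunas, \emph{Free-by-cyclic groups are equationally Noetherian}, preprint, 2024.

\bibitem[Lin25]{Lin25} M.~Linton, \emph{The geometry of subgroups of mapping tori of free groups}, arXiv:2510.03145.

\bibitem[Lin25b]{Lin25b} M.~Linton, \emph{Embedding finitely generated free-by-cyclic groups in \{finitely generated free\}-by-cyclic groups}, preprint, 2025.

\bibitem[Mac02]{Mac02} N.~Macura, \emph{Detour functions and quasi-isometries}, Q. J. Math. 53 (2002).

\bibitem[Mit04]{Mit04} M.~Mitra, \emph{Height in splittings of hyperbolic groups}, Proc. Indian Acad. Sci. Math. Sci. 114 (2004).

\bibitem[MR18]{MR18} M.~Mj and K.~Rafi, \emph{Algebraic ending laminations and quasiconvexity}, Algebr. Geom. Topol. 18 (2018).

\bibitem[Mut24]{Mut24} J.~P.~Mutanguha, \emph{On polynomial free-by-cyclic groups}, preprint, 2024.

\bibitem[Ngu26]{Ngu26} H.~T.~Nguyen, \emph{Subgroup distortion in free-by-cyclic groups with linearly growing monodromy}, arXiv:2611.16111.

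\bibitem[OAI26]{OAI26} OpenAI, \emph{Virtual compact specialness of hyperbolic one-relator groups}, preprint, 2026, github.com/openai/math.

\bibitem[Osi06]{Osi06} D.~Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

\bibitem[Osi06b]{Osi06b} D.~Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. 16 (2006).

\bibitem[SS90]{SS90} G.~P.~Scott and G.~A.~Swarup, \emph{Geometric finiteness of certain Kleinian groups}, Proc. Amer. Math. Soc. 109 (1990).

\bibitem[Sta83]{Sta83} J.~Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983).

\end{thebibliography}

\end{document}
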